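\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}
\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\const{{\rm const}}

\begin{document}

\title{Tetraspherical Coordinates and the Blaschke--Bol Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A planar 3-web is hexagonal if it is locally diffeomorphic to three families of parallel lines. In 1938 Blaschke and Bol asked for all hexagonal webs whose leaves are circles. The known classifications assume that the circles form algebraic families of low degree, or that the web has a continuous symmetry. We solve the problem for arbitrary smooth webs. There are four types: webs given by a cubic curve of reducible members in a net of cyclides, Wunderlich's webs, products and sums of two circles, and webs invariant under rotations, dilatations or translations. In particular, the leaves always form an algebraic curve of degree at most six in the space of circles. The proof uses tetraspherical coordinates, as in the treatment of B\^ocher contractions by Kalnins, Miller and Subag. For each pair of families, either the exchange of the two intersection points is an automorphism of the function field of the web, or a rescaling turns both families into straight lines on a plane or a quadric in 3-space.

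\medskip\noindent
{\it Key words:} hexagonal webs; circles; tetraspherical coordinates; cyclides

\noindent
{\it Mathematics Subject Classification:} 53A60; 14C21; 51B10
\end{abstract}

\section{Introduction}

A planar 3-web consists of three pairwise transverse smooth foliations of a domain. It is {\it hexagonal} if near each point the foliations have first integrals $u_i$, $du_i\ne0$, with
\begin{equation}\label{hex}
u_1+u_2+u_3=0 .
\end{equation}
A {\it web of circles} is a web whose leaves are arcs of circles or straight lines. Circles are points of a projective 3-space, so the leaves of such a web trace three arcs in that space. These arcs make up the {\it polar curve}. The Blaschke--Bol problem \cite{BB} is to find all hexagonal webs of circles.

We recall the principal results on this problem.
\begin{itemize}\itemsep=0pt
\item A web of straight lines is hexagonal if and only if the lines are tangent to a curve of class three (Graf and Sauer \cite{GS}). This also settles the case of a plane polar curve \cite{Strubecker,Volk}.
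\item Wunderlich \cite{Wunderlich} found hexagonal webs of circles doubly tangent to a bicircular quartic, and webs with rotational symmetry.
\item The hexagonal webs formed by three pencils were classified by Shelekhov \cite{Shelekhov}, following work of Balabanova, Erdo\u gan and Lazareva.
\item Nilov \cite{Nilov} constructed five further webs, mostly related to conics. Pottmann, Shi and Skopenkov \cite{PSS} treated the analogous question on Darboux cyclides in space.
\item Agafonov \cite{Agafonov} classified the webs whose polar curve is a reducible cubic, and the webs with a one-parameter group of M\"obius symmetries.
\end{itemize}
As far as we know, every earlier classification in the plane restricts the polar curve or assumes a symmetry, and it was not known that the polar curve must be algebraic. Here we make no such assumption.

\subsection{The hexagonal webs of circles}\label{list}

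Let $\zeta$ be a complex coordinate in the plane. Circles are given by linear forms in $|\zeta|^2,\zeta,\bar\zeta,1$. A curve given by a quadratic form in these quantities is a {\it cyclide}, and a 3-dimensional linear space of cyclides is a {\it net}. In the following list, the only restriction on the parameters is that the three families be pairwise transverse foliations by real circles.

\medskip\noindent
{\bf Type I, nets of cyclides}: Take a net, and a reduced cubic curve $\mathcal K$ in its projective plane, every point of which is a product of two linear forms. The members of the net through a point of the plane form a line, which meets $\mathcal K$ in three members. The leaves through the point are the factors of these three members that vanish there.

\medskip\noindent
{\bf Type II, Wunderlich's webs}: With complex constants $a_j$, $b_j$ and real variables $\varphi_j$,
\[
\zeta=\frac{a_1e^{i\varphi_1}+a_2e^{i\varphi_2}+a_3e^{i\varphi_3}}{b_1e^{i\varphi_1}+b_2e^{i\varphi_2}+b_3e^{i\varphi_3}} .
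\]
The leaves are the curves $\varphi_j-\varphi_k=\const$.

\medskip\noindent
{\bf Type III, products and sums of circles}: Let $a(s)$, $b(t)$ be M\"obius functions, with complex coefficients, of real variables $s$, $t$. The leaves are the level curves of
\begin{enumerate}\itemsep=0pt
\item $s$, $t$ and $\arg\zeta$, where $\zeta=a(s)b(t)$, or
\item $s$, $t$ and $|\zeta|$, where $\zeta=a(s)b(t)$, or
\item $s$, $t$ and $\operatorname{Im}\zeta$, where $\zeta=a(s)+b(t)$.
\end{enumerate}

\noindent
{\bf Type IV, invariant webs}: Take a one-parameter group of rotations, dilatations or translations. One family consists of its trajectories. Each of the other two consists of the images of a circle under the group.

\begin{Theorem}\label{main}
A smooth $3$-web of circles is hexagonal if and only if it is locally M\"obius equivalent to a web of type {\rm I}, {\rm II}, {\rm III} or {\rm IV}.
\end{Theorem}

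\begin{Corollary}\label{degree}
The polar curve of a hexagonal web of circles is algebraic, of degree at most six. Either it is an irreducible cubic, or all its components are lines and conics.
\end{Corollary}

The types overlap, and we do not list pairwise inequivalent normal forms within a type. Webs of type I have polar curves of degree three, the degree studied in \cite{Agafonov,Shelekhov}. We know only special cases of type III from the literature on webs.

\subsection{Circles, cyclides and the conformal algebra}

The choice of coordinates is taken from the work of Kalnins, Miller and Subag \cite{KMS} on superintegrable systems, which builds on B\^ocher's thesis \cite{Bocher}. They make the conformal group linear by passing to tetraspherical coordinates, separate $\zeta$ from $\bar\zeta$ by means of $\mathfrak{so}(4,\C)=\mathfrak{so}(3,\C)\oplus\mathfrak{so}(3,\C)$, and simplify a system by rescaling it. B\^ocher's linear families of quadratic forms on the null cone then organize the result.

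We apply the first two steps to webs. In tetraspherical coordinates a circle is a linear form, and the splitting of the conformal algebra turns this form into a $2\times2$ matrix, defined up to a factor. For two families of circles we look for factors, constant along the leaves, that straighten both families into lines in 3-space. If they do not exist, the function field of the web has an involution. Three such involutions produce Miquel's configuration of six circles, and with it a net of cyclides.

The matrix description of circles is related to the quaternionic parametrizations of Skopenkov and Krasauskas \cite{SK}, in whose work products and sums of circles also occur. Apart from classical projective geometry, we use two published results.

\begin{Theorem}[Graf--Sauer, dual form \cite{GS,PP}]\label{GS}
Let $q_i(u_i)$ be three holomorphic arcs in $\P^2$. Suppose that $q_1$, $q_2$, $q_3$ are distinct and collinear when \eqref{hex} holds, and that the line through them depends on two parameters. Then the arcs lie on a cubic curve. Conversely, the three intersection points of a variable line with a reduced cubic have local parameters that satisfy \eqref{hex}.
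\end{Theorem}

\begin{Theorem}[Rosenlicht \cite{Rosenlicht}]\label{Ros}
A nowhere vanishing regular function on a product of two irreducible complex algebraic varieties is a product of such functions on the factors.
\end{Theorem}

Section~\ref{tetra} reduces Theorem~\ref{main} to a holomorphic statement. Section~\ref{field} establishes the alternative for a pair of families, and Section~\ref{class} carries out the classification.

\section{Tetraspherical coordinates}\label{tetra}

We treat $z=\zeta$ and $w=\bar\zeta$ as independent coordinates on $Q=\P^1\times\P^1$. The tetraspherical coordinates
\begin{equation}\label{tc}
x_1=z+w,\qquad x_2=i(z-w),\qquad x_3=zw-1,\qquad x_4=i(zw+1)
\end{equation}
satisfy $\sum x_j^2=0$ and identify $Q$ with a smooth quadric. The conformal group acts by independent M\"obius changes of $z$ and $w$, which we use freely.

{\bf Circles and cyclides}: The linear forms in the $x_j$ make up the 4-dimensional space $V$ of forms
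\[
\gamma=Azw+Bz+Cw+D
\]
of bidegree $(1,1)$. We call $\gamma$ a {\it circle} if $AD\ne BC$. It is then the graph of a M\"obius map $w=M(z)$. The other nonzero forms are the {\it point circles} $(z-z_0)(w-w_0)$, with $z_0,w_0\in\P^1$. Two distinct circles meet in two points, counted with multiplicity. Three linearly independent forms have at most one common zero. A cyclide is a form of bidegree $(2,2)$, that is, a quadratic form in the $x_j$ modulo $\sum x_j^2$.

{\bf Pencils}: By the Jordan normal form, a pencil that contains a circle is equivalent to $w/z=\const$ or to $w-z=\const$. Its members are the trajectories of the {\it group of the pencil}, which is $(z,w)\mapsto(\lambda z,\lambda w)$ or $(z,w)\mapsto(z+\lambda,w+\lambda)$, respectively.

\subsection{The complex webs}\label{complex}

The four types have the following complex versions.
\begin{enumerate}\itemsep=0pt
\item[I.] The construction of Section~\ref{list}, with complex coefficients.
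\item[II.] $z=\sum a_jy_j\big/\sum b_jy_j$ and $w=\sum\tilde a_jy_j^{-1}\big/\sum\tilde b_jy_j^{-1}$, where $j=1,2,3$. The leaves are $y_j/y_k=\const$.
\item[III.] $z=a(s)b(t)$, $w=\tilde a(s)\tilde b(t)$, with the level curves of $s$, $t$, $w/z$; or $z=a(s)+b(t)$, $w=\tilde a(s)+\tilde b(t)$, with the level curves of $s$, $t$, $w-z$. Here $a,b,\tilde a,\tilde b$ are M\"obius functions.
\item[IV.] One family is a pencil, and the other two are invariant under its group.
\end{enumerate}
Each real web of Section~\ref{list} complexifies to one of these. For the webs with leaves $|\zeta|=\const$, replace $w$ by $1/w$.

All these webs are hexagonal. A web of type I is the pull-back of the linear web of Theorem~\ref{GS} under the map that sends a point to the line of cyclides through it. In types II and III, both $z$ and $w$ are M\"obius functions of one parameter along the leaves of the parametrized families, so these leaves are circles. The relation \eqref{hex} is visible from the formulas, after taking logarithms if necessary. In type IV choose coordinates $(\vartheta,r)$ in which the group translates $\vartheta$. The first integrals are then $\vartheta-f_1(r)$, $f_2(r)-\vartheta$ and $f_1(r)-f_2(r)$.

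This proves one direction of Theorem~\ref{main}. The other will follow from the next statement.

\begin{Theorem}\label{cmain}
Near a generic point, every holomorphic hexagonal web of circles on $Q$ is equivalent to a web of one of the complex types {\rm I}--{\rm IV}.
\end{Theorem}

\subsection{Analyticity}

Write $\gamma_i(u_i)$ for the circles of a hexagonal web. Let $x=(z,w)$ be their common point, regarded as a function on the plane \eqref{hex}.

\begin{Lemma}\label{analytic}
A smooth hexagonal web of circles is real analytic, and so are the $u_i$.
\end{Lemma}

\begin{proof}
Normalize one coefficient of each $\gamma_i$ to be $1$, and write $x$ as the vector $(zw,z,w,1)$. Fix $u_2$. The intersection point $x(\tau)$ of $\gamma_2(u_2+\tau)$ and $\gamma_3(u_3-\tau)$ is an analytic function of these two circles. It moves regularly along $\gamma_1$. Hence $x,x',x''$ span the plane $\gamma_1=0$, and $\det(x,x',x'',x''')=0$.

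At $\tau=0$, the derivative $\gamma_3'''$ enters $x'''$ only through a displacement along $\gamma_2$ by a nonzero multiple of the value $\gamma_3'''(x)$. Since $\gamma_2$ is transverse to $\gamma_1$, we can solve for this value. It is an analytic function of $\gamma_3,\gamma_3',\gamma_3''$.

Three fixed values of $u_2$ give three distinct points $x$ of $\gamma_3$. The values of $\gamma_3'''$ at these points determine it modulo $\gamma_3$, and the normalization determines it completely. So $\gamma_3(u_3)$ solves an analytic ordinary differential equation. The same holds for $\gamma_1$ and $\gamma_2$.
\end{proof}

\section{The function field of a web}\label{field}

From now on the web is holomorphic and hexagonal. All functions are meromorphic germs, and we move the base point to a generic position when convenient. We denote by $C_i$ the family $\gamma_i(u_i)$, viewed as an arc in $\P(V)$. We call $C_i$ a pencil or a conic if it lies on a line or on a smooth conic. Any two of the $u_i$ are independent variables.

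\subsection{Two consequences of hexagonality}

\begin{Lemma}\label{coset}
Let $\{i,j,k\}=\{1,2,3\}$. Suppose that $f(u_i)$ and $g(u_j)$ are nonconstant and that $g=N(u_k)(f)$, where $N(u_k)$ is a M\"obius map. After constant M\"obius changes of $f$ and $g$, either all $N(u_k)$ are multiplications or all are translations.
\end{Lemma}

\begin{proof}
Differentiate with $u_i$ fixed. The vector field $N'N^{-1}$ on $\P^1$ has the value $-g'(u_j)$ at the point $g(u_j)$. It is therefore nonzero and independent of $u_k$. Thus $N=\exp(u_k\theta)N_0$ with $0\ne\theta\in\mathfrak{sl}(2,\C)$, and we put $\theta$ in Jordan form.
\end{proof}

\begin{Lemma}\label{net}
Let $q_i(u_i)$ be the product of $\gamma_i(u_i)$ and a nonzero element of $V$ that depends only on $u_i$. If $q_1,q_2,q_3$ are linearly dependent whenever \eqref{hex} holds, then the web is of type {\rm I}.
\end{Lemma}

\begin{proof}
Each $q_i$ is projectively nonconstant, so generically no two are proportional. Differentiating the linear relation with $u_3$ fixed shows that $q_1,q_1',q_2,q_2'$ are linearly dependent. For fixed $u_2$, the arc $q_1$ is therefore projectively constant modulo the span of $q_2,q_2'$. So it lies in a plane containing this tangent line of the arc $q_2$.

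If the arc $q_1$ spans a plane, it follows that this plane contains the arc $q_2$. The same holds with the indices exchanged. If both arcs lie on lines, these lines are coplanar. In every case the two arcs, and hence the third, lie in a net.

They do not lie in a pencil, because a pencil has only one member through a generic point $x$. So the line through $q_1$ and $q_2$ depends on two parameters, and it consists of the members of the net through $x$. By Theorem~\ref{GS} the arcs lie on a cubic $\mathcal K$. The generic such line meets $\mathcal K$ in the three distinct points $q_i$. Hence $\mathcal K$ is reduced and each of its components contains one of the arcs. Being a product is a closed condition, so every point of $\mathcal K$ is a product.
\end{proof}

If $\gamma_1,\gamma_2,\gamma_3$ are linearly dependent, we multiply them by a fixed element of $V$ and obtain type I. This applies, for instance, when all the circles pass through a fixed point. {\it Until the end of Section~\ref{cases} we assume that $\gamma_1,\gamma_2,\gamma_3$ are linearly independent.}

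\subsection{Involutions and split pairs}

Let $L$ be the field generated over $\C$ by $z$, $w$ and all their partial derivatives with respect to $u_1$, $u_2$. Let $K_i\subset L$ be the subfield of functions that depend only on $u_i$. It is stable under differentiation, and a function algebraic over $K_i$ depends only on $u_i$. A M\"obius map is determined rationally by its 2-jet, so we may take $\gamma_i$ to have coefficients in $K_i$.

Let $\{i,j,k\}=\{1,2,3\}$. Since $x\in\gamma_i\cap\gamma_j$, the field $K_iK_j(z,w)$ has degree at most two over $K_iK_j$. It is stable under differentiation, so it equals $L$. We say that the pair $\{i,j\}$ {\it splits} if $L=K_iK_j$.

If $\{i,j\}$ does not split, let $\iota_k$ be the nontrivial automorphism of $L$ over $K_iK_j$. It commutes with differentiation and so preserves $K_k$. Moreover $\iota_kx\ne x$, and as divisors
\begin{equation}\label{int}
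\gamma_i\cap\gamma_j=x+\iota_kx .
\end{equation}
The point $x$ is the only common zero of the three $\gamma_i$, so $L=K_1K_2K_3$. Each $\iota_k$ preserves $K_k$ and fixes the other two subfields. Hence those of the $\iota_k$ that exist commute.

To analyze a split pair we use homogeneous coordinates $z=\xi_1/\xi_2$, $w=\eta_1/\eta_2$ and the projection
\[
\pi\colon\ \P^3\dashrightarrow Q,\qquad(\xi_1:\xi_2:\eta_1:\eta_2)\mapsto(z,w).
\]
Its fibres are the lines meeting both of the skew lines $\xi=0$ and $\eta=0$. We call them {\it transversals}. For $M\in{\rm GL}(2,\C)$, the line $\eta=M\xi$ is mapped isomorphically onto the circle $w=M(z)$. Rescaling $M$ changes the line but not the circle.

\begin{Proposition}\label{split}
If $\{1,2\}$ splits, then one of the following holds.
\begin{itemize}\itemsep=0pt
\item {\rm Plane pair:} all circles of $C_1$ and $C_2$ pass through one fixed point.
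\item {\rm Quadric pair:} the families $C_1$, $C_2$ are the images under $\pi$ of the two rulings of a smooth quadric $\Sigma\subset\P^3$. The rulings have parameters $s\in K_1$ and $t\in K_2$, and $x$ is the image of the point $(s,t)\in\Sigma$.
\end{itemize}
\end{Proposition}

\begin{proof}
Represent $\gamma_i$ by $M_i\in{\rm GL}(2,K_i)$, and $z$ by $\xi\in L^2$. Then $M_1\xi=\lambda M_2\xi$ with $\lambda\in L=K_1K_2$. Choose smooth irreducible affine varieties $Y_i$ whose coordinate rings are contained in $K_i$. Take them so that the entries of $M_i^{\pm1}$ are regular on $Y_i$ and $\lambda$ is a rational function on $Y_1\times Y_2$. This is possible because $K_1$ and $K_2$ consist of functions of independent variables, and so are linearly disjoint.

Now $\lambda$ is an eigenvalue of $M_2^{-1}M_1$, and $\lambda^{-1}$ is an eigenvalue of its inverse. Both are integral over the coordinate ring of $Y_1\times Y_2$, which is normal. So both are regular, and Theorem~\ref{Ros} gives $\lambda=\lambda_1\lambda_2$ with $\lambda_i\in K_i$. After rescaling each $M_i$ within $K_i$ we have $M_1\xi=M_2\xi$.

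The point $(\xi:M_1\xi)$ now sweeps out a surface carrying two families of straight lines, $\eta=M_1(u_1)\xi$ and $\eta=M_2(u_2)\xi$. Such a surface lies in a plane or in a smooth quadric. In the quadric case the two families belong to the two rulings.

In the plane case, the plane meets both $\xi=0$ and $\eta=0$, so it contains a transversal. Every line of the plane meets this transversal. Hence every circle passes through its image.
\end{proof}

\subsection{Miquel's configuration}

\begin{Proposition}\label{miquel}
Suppose that $\{1,3\}$ and $\{2,3\}$ do not split. If $\{1,2\}$ does not split, or is a plane pair, then the web is of type {\rm I}.
\end{Proposition}

\begin{proof}
Put $q_1=\gamma_1\,\iota_1(\gamma_1)$ and $q_2=\gamma_2\,\iota_2(\gamma_2)$. By \eqref{int} and its conjugates, both cut the divisor
\[
x+\iota_1x+\iota_2x+\iota_1\iota_2x
\]
on $\gamma_3$. Therefore
\[
q_1-\lambda q_2=\gamma_3\,\ell
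\]
for some nonzero $\lambda\in L$ and some $\ell\in V\otimes L$. Write $\gamma_1\cap\gamma_2=x+x^*$. On $\gamma_1$, the form $q_2$ cuts $x+x^*+\iota_2x+\iota_2x^*$, while $\gamma_3$ cuts $x+\iota_2x$. So $\ell$ cuts $x^*+\iota_2x^*$ on $\gamma_1$. In the same way it cuts $x^*+\iota_1x^*$ on $\gamma_2$.

Suppose that $\{1,2\}$ does not split, so that $x^*=\iota_3x$. The points $x,\iota_1x,\iota_2x$ of $\gamma_3$ are distinct, since $\iota_1x=\iota_2x$ would be a second common point of all three circles. Their images under $\iota_3$ lie on both $\ell$ and the circle $\iota_3(\gamma_3)$. Hence $\ell$ is proportional to $\iota_3(\gamma_3)$.

Suppose instead that $\{1,2\}$ is a plane pair. Then $x^*$ is its fixed point, and $\ell$ cuts $2x^*$ on both $\gamma_1$ and $\gamma_2$. These circles are transverse at $x^*$. So $\ell$ is singular there, and is the point circle at $x^*$.

In both cases $\ell$ depends projectively only on $u_3$, and Lemma~\ref{net} applies.
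\end{proof}

\section{Classification of hexagonal webs of circles}\label{class}

\subsection{Quadric pairs}

Let $\{1,2\}$ be a quadric pair. We write $S$, $T$ for the coordinates on $\Sigma\cong\P^1\times\P^1$, and $s$, $t$ for their values on the web. The restrictions of $\xi_1,\xi_2,\eta_1,\eta_2$ to $\Sigma$ form a {\it basis} of the forms of bidegree $(1,1)$ in $(S,T)$. The functions $z$ and $w$ are nonconstant M\"obius functions of each variable. A form $\gamma\in V$ pulls back to the form
\[
\Phi_\gamma=A\xi_1\eta_1+B\xi_1\eta_2+C\xi_2\eta_1+D\xi_2\eta_2
\]
of bidegree $(2,2)$, and the map $\gamma\mapsto\Phi_\gamma$ is linear and injective. We call $\gamma$ {\it decomposable} if $\Phi_\gamma$ is the product of a form in $S$ and a form in $T$.

\begin{Lemma}\label{quadric}
The following statements hold, also with the two families exchanged.
\begin{enumerate}\itemsep=0pt
\item[\rm(a)] $C_2$ is a pencil, or a conic with birational parameter $t$.
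\item[\rm(b)] If $C_2$ is a pencil, then $C_1$ is invariant under its group. If $C_1$ is a pencil too, then $C_1$, $C_2$ are equivalent to $zw=\const$, $w/z=\const$.
\item[\rm(c)] If a circle $\gamma$ is decomposable, then $C_1$ or $C_2$ is a pencil containing $\gamma$.
\item[\rm(d)] If all circles of $C_2$ pass through a point $p$, then there is a linear form in $S$ that divides $\Phi_\gamma$ for every $\gamma$ through $p$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) The maps $s\mapsto z$ and $s\mapsto w$ have matrices linear in $t$. So $\gamma_2$ can be taken quadratic in $t$.

(b) Let $C_2$ be $w/z=\const$. As functions of $s$, the maps $z$ and $w$ have the same zero and the same pole. The forms $\xi_1,\eta_1$ are not proportional, so they share a linear factor in $S$ alone. The same is true of $\xi_2,\eta_2$. We move these factors to $S=0$ and $S=\infty$.

Now let $C_2$ be $w-z=\const$. Then $\xi_2,\eta_2$ share a factor, which we move to $S=\infty$. The coefficient of $s$ is the same in $z$ and $w$. It can be written with either of two nonproportional linear denominators in $t$, so it is constant. In the two cases we obtain
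\begin{equation}\label{normal}
z=s\,a(t),\quad w=s\,b(t),\qquad\text{or}\qquad z=s+a(t),\quad w=s+b(t).
\end{equation}
The group of the pencil acts on $s$ alone, so it preserves $C_1$.

By the basis property, $a$ and $b$ have different poles. In the first case they also have different zeros. So the circle $(z,w)=(a(t),b(t))$ has $A\ne0$, and in the first case also $D\ne0$. In the second case its translates span a 3-dimensional space. In the first case $C_1$ consists of the forms $Azw+s(Bz+Cw)+s^2D$, which lie in a pencil only if $B=C=0$.

(c) The equation $\Phi_\gamma=0$ defines a smooth quadric in $\P^3$, one of whose rulings consists of the transversals over $\gamma$. It meets $\Sigma$ in two lines $S=\const$ and two lines $T=\const$, counted with multiplicity. Each of the former meets each of the latter, so one of these two sets consists of transversals. Say it is the first. Then all circles of $C_2$ cut the same divisor of degree two on $\gamma$. They therefore lie in a pencil containing $\gamma$.

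(d) The transversal over $p$ meets infinitely many lines $T=\const$. So it lies on $\Sigma$ and is a line $S=\const$. The form $\Phi_\gamma$ vanishes on it.
\end{proof}

\subsection{Separated pencils}

We call $C_3$ a {\it separated pencil} if it is spanned by forms $k$, $k'$ such that one of the following holds, with nonconstant rational functions $f$, $g$:
\begin{itemize}\itemsep=0pt
\item $k/k'=f(s)g(t)$, and both $k$ and $k'$ are decomposable (multiplicative case);
\item $k/k'=f(s)+g(t)$, and $k'$ is decomposable (additive case).
\end{itemize}

\begin{Proposition}\label{separated}
If $\{1,2\}$ is a quadric pair and $C_3$ is a separated pencil, then the web is of type {\rm I}, {\rm III} or {\rm IV}.
\end{Proposition}

\begin{proof}
{\it Step $1$: $k'$ is a circle, or $k$ is a circle in the multiplicative case.} In the multiplicative case $k$ and $k'$ can be exchanged, so let $k'$ be a circle. By Lemma~\ref{quadric}(c) we may assume that $C_2$ is a pencil containing $k'$.

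Use the form \eqref{normal}. The generator of the group of $C_2$ is
\[
\theta=z\partial_z+w\partial_w=s\partial_s\qquad\text{or}\qquad\theta=\partial_z+\partial_w=\partial_s .
\]
It acts linearly on $V$, with $k'$ as an eigenvector. Hence $\theta(k/k')=k''/k'$ for some $k''\in V$. We find $k''/k'=\theta f$ in the additive case, and $k''/k=\theta f/f$ in the multiplicative case.

If this function of $s$ is constant, then $C_3$ is invariant under the group. So is $C_1$, and the web is of type IV.

Otherwise $C_1$ is a pencil, which contains $k'$ in the additive case and $k$ in the multiplicative case. By Lemma~\ref{quadric}(b), $C_1$ and $C_2$ are $zw=\const$ and $w/z=\const$. They have no common member, which excludes the additive case. So $k=Azw+D$, and $AD\ne0$ because $\theta f/f$ is nonconstant. After rescaling $z$ and $w$ we have $k=x_3$ and $k'=x_1$ in the notation \eqref{tc}.

The three families are now the level curves of $x_3/x_4$, $x_1/x_2$ and $x_1/x_3$. They give three lines of products in the net spanned by the squares $x_j^2$. This is type I.

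{\it Step $2$: the multiplicative case with two point circles.} The pencil contains circles, so $k$ and $k'$ have no common factor. We may take $k=w$ and $k'=z$. Then $\xi_2\eta_1$ and $\xi_1\eta_2$ are products of a form in $S$ and a form in $T$. So is each of $\xi_1,\xi_2,\eta_1,\eta_2$. This is the first form of type III.

{\it Step $3$: the additive case with $k'$ a point circle.} We may take $k'=1$, and then either $k=w-z$ or $k=zw$. Since $k'$ is decomposable,
\[
\xi_2=\alpha(S)\beta(T),\qquad\eta_2=\tilde\alpha(S)\tilde\beta(T),
\]
with linear forms $\alpha,\beta,\tilde\alpha,\tilde\beta$. Denote their zeros by $s_1,t_1,s_2,t_2$, in this order.

Let $k=w-z$. Then $z_{st}=w_{st}$. These derivatives are constant multiples of $\xi_2^{-2}$ and $\eta_2^{-2}$, and $\xi_2,\eta_2$ are not proportional. So both vanish, and we have the second form of type III.

It remains to exclude $zw=f(s)+g(t)$. Here $f$ and $g$ have degree at most two. Suppose that $\deg g=2$. For generic $s$, the zeros of $z$ and $w$ are the two roots of $g(t)=-f(s)$, and both roots move with $s$. So $\xi_1=0$ and $\eta_1=0$ are the graphs of distinct M\"obius maps $\mu$, $\tilde\mu$ with
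\[
g\circ\mu=g\circ\tilde\mu=-f .
\]
Thus $\deg f=2$, the poles of $f$ are $s_1,s_2$, and the poles of $g$ are $t_1,t_2$. If $s_1=s_2$, then $t_1=t_2$, and $\xi_2,\eta_2$ are proportional. Otherwise $t_1\ne t_2$, and one of $\mu,\tilde\mu$ sends $s_1$ to $t_2$ and $s_2$ to $t_1$. Then $\xi_1$ or $\eta_1$ vanishes at $(s_1,t_2)$ and $(s_2,t_1)$, so it lies in the span of $\xi_2,\eta_2$. Both outcomes contradict the basis property. The case $\deg f=2$ is symmetric.

Suppose finally that $\deg f=\deg g=1$. In each variable, a zero of one of $z$, $w$ cancels the pole of the other. So $\tilde\alpha\mid\xi_1$ or $\alpha\mid\eta_1$, and also $\tilde\beta\mid\xi_1$ or $\beta\mid\eta_1$. The curve $f+g=0$ is irreducible of bidegree $(1,1)$, so one of $\xi_1,\eta_1$ is irreducible. The other then has both factors, and is proportional to $\eta_2$ or $\xi_2$. This is again a contradiction.
\end{proof}

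\subsection{Proof of Theorem~\ref{cmain}}\label{cases}

By Proposition~\ref{split}, each split pair is a plane pair or a quadric pair. Up to a permutation of the indices there are four cases.

\begin{itemize}
\item {\bf Case 1: there is no quadric pair, and at most one pair splits.} The web is of type I by Proposition~\ref{miquel}.

\item {\bf Case 2: there is no quadric pair, and $\{1,2\}$, $\{1,3\}$ are plane pairs.} Their fixed points are distinct, since the $\gamma_i$ are independent. Both lie on the circles of $C_1$, so they differ in both coordinates. We place them at $(\infty,\infty)$ and $(0,0)$, respectively. The three families are
\[
w=sz,\qquad pz+w=\beta,\qquad\tilde pz+w=\tilde\beta zw,
\]
with $s\in K_1$, with $p,\beta\in K_2$, with $\tilde p,\tilde\beta\in K_3$, and with $p\tilde p\ne0$. Eliminating $z$ and $w$ gives
\[
(s+p)(s+\tilde p)=\beta\tilde\beta s .
\]

Suppose that $\{2,3\}$ does not split. Then $\iota_1s\in K_1$ is the other root of this equation. So $p\tilde p$ and $\beta\tilde\beta-p-\tilde p$ depend only on $u_1$. Differentiate with $u_1$ fixed, and let a dot denote the derivative of a function with respect to its own variable. We obtain a constant $\kappa$ with
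\[
\dot p/p=\dot{\tilde p}/\tilde p=\kappa,\qquad\dot\beta\tilde\beta-\beta\dot{\tilde\beta}=\kappa(p-\tilde p).
\]
If $\kappa=0$, then $p$ and $\tilde p$ are constant. The families $C_2$, $C_3$ are invariant under the group of $C_1$, and the web is of type IV.

If $\kappa\ne0$, the right side of the last equation has rank two in $K_2\otimes K_3$. This forces $\beta=c+dp$ and $\tilde\beta=\tilde c+\tilde d\tilde p$ with constant coefficients. Substitution gives $d\tilde c=c\tilde d=1$. All circles of $C_2$ and $C_3$ then pass through $(d,c)$.

If $\{2,3\}$ splits, it is a plane pair. So we are left with the case in which $C_2$ and $C_3$ also have a fixed common point. It differs from the other two points in both coordinates, and we place it at $(1,1)$. The families are the pencils through the pairs of vertices of a triangle. This is the web of type II with
\[
z=\frac{y_1-y_3}{y_2-y_3},\qquad w=\frac{y_1^{-1}-y_3^{-1}}{y_2^{-1}-y_3^{-1}} .
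\]
Indeed, here $w/z=y_2/y_1$ and $(w-1)/(z-1)=y_3/y_1$, and the quotient of these two functions defines the third pencil.

\item {\bf Case 3: $\{1,2\}$ is the only quadric pair.} We show that $C_3$ is a separated pencil. Start from $\Phi_{\gamma_3}$, which has coefficients in $K_3$ and vanishes at $(s,t)$.

If $\{2,3\}$ does not split, put $P(S)=(S-s)(S-\iota_1s)$. The two roots are distinct, since $\iota_1$ fixes $t$ and moves $x$. If $\{2,3\}$ is a plane pair, put $P(S)=S-s$, and divide $\Phi_{\gamma_3}$ by the constant linear factor given by Lemma~\ref{quadric}(d). Treat the pair $\{1,3\}$ in the same way, defining $R(T)$. Call the resulting form $\Psi(S,T)$. It has bidegree $(\deg P,\deg R)$. Applying the available involutions, we see that it vanishes at every pair consisting of a root of $P$ and a root of $R$.

As a tensor, $\Psi$ has rank at most two. This is automatic if one of the degrees is one. Otherwise it follows from the vanishing on a $2\times2$ grid. The rank is not one, because neither $s$ nor $t$ is algebraic over $K_3$.

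The forms $\Psi(S,T_0)$, $T_0\in\P^1$, therefore span a 2-dimensional space that depends only on $u_3$. It contains $\Psi(S,t)$, which is a nonzero multiple of $P(S)$. But $P$ depends only on $u_1$ and is projectively nonconstant. So this space is constant, with a basis $f_0(S),f_1(S)$. In the same way we obtain $g_0(T),g_1(T)$.

Put $f=f_0/f_1$ and $g=g_0/g_1$. The equation $\Psi(s,t)=0$ reads $g(t)=N(u_3)(f(s))$ with a M\"obius map $N$. By Lemma~\ref{coset} we may choose the bases so that $\Psi$ is proportional to
\[
f_1g_0-\lambda(u_3)f_0g_1\qquad\text{or}\qquad f_1g_0-f_0g_1-\lambda(u_3)f_1g_1 .
\]
Restoring the constant factors, we find that $C_3$ is a separated pencil. Proposition~\ref{separated} applies.

\item {\bf Case 4: $\{1,2\}$ and $\{2,3\}$ are quadric pairs.} If $C_2$ is a pencil, the web is of type IV by Lemma~\ref{quadric}(b). Otherwise $C_2$ is a conic, and we can use the same parameter $t$ on both quadrics. Let $r\in K_3$ be the other parameter on the second quadric.

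For fixed $t$, the coordinate $z$ is a M\"obius function of $s$ and also of $r$. So $r=N(t)(s)$, where $N$ is rational in $t$. By Lemma~\ref{coset} we may assume that
\[
r=s\,h(t)\qquad\text{or}\qquad r=s+h(t),
\]
with a nonconstant rational function $h$. On the first quadric $\Sigma$, the curve $r=\const$ is irreducible of bidegree $(1,\deg h)$. Its equation divides $\Phi_{\gamma_3}$. Hence $\deg h\le2$.

\begin{enumerate}
\item[i)] {\it $\deg h=1$.} We take $h=t$. For fixed $r$, both $z$ and $w$ have degree one in $t$. Substituting $S=r/T$ or $S=r-T$ into $c_0+c_1S+c_2T+c_3ST$, and clearing denominators, gives
\[
c_1r+(c_0+c_3r)T+c_2T^2\qquad\text{or}\qquad c_0+c_1r+(c_2-c_1+c_3r)T-c_3T^2 .
\]
The quadratics obtained from $\xi_1$ and $\xi_2$ must have a common root for generic $r$. These two forms have only finitely many common zeros on $\Sigma$. So the root is $T=0$ or $T=\infty$ in the first case, and $T=\infty$ in the second. The same applies to $\eta_1$ and $\eta_2$.

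In the second case all four forms have $c_3=0$, which contradicts the basis property. In the first case, each of the two pairs of forms lies in the span of $1,S,ST$ or in the span of $1,T,ST$. By the basis property they lie in different spans. Take for $(y_1,y_2,y_3)$ the triple $(1,s,st)$ or the triple of its reciprocals. We obtain type II.

\item[ii)] {\it $\deg h=2$.} Then $\Phi_{\gamma_3}$ is the equation of the curve $r=\const$ multiplied by a linear form in $S$. If this linear form is projectively constant, then $C_3$ is a separated pencil, and Proposition~\ref{separated} applies.

We show that it cannot vary. If it did, its zero set would be a moving line $S=\const$ that maps onto $\gamma_3$. So $C_1$ and $C_3$ would lie on the same curve. Two of its circles pass through a generic point, so by Lemma~\ref{quadric}(a) it is a conic. It spans a 3-dimensional space $\Pi\subset V$.

Choose $T$ so that $h$ is a M\"obius function of $T^2$. Then $\Phi_\gamma$ is even in $T$ for all $\gamma\in\Pi$. Write $V=\Pi\oplus\C y$ and express the relation $\sum x_j^2=0$ in these terms. If the determinant form $AD-BC$ is nondegenerate on $\Pi$, we take $y$ orthogonal to $\Pi$. Then $y$ is a circle, and the relation is $y^2=q$, with $q$ quadratic in elements of $\Pi$. Otherwise the relation is $yy'=q$, with $0\ne y'\in\Pi$. So $\Phi_y$ is even or odd in $T$, and it can be odd only if $y$ is a circle.

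If $\Phi_y$ is even, then $\pi(S,T)=\pi(S,-T)$. This is impossible, since $z$ is a M\"obius function of $T$. If $\Phi_y$ is odd, it equals $T$ times a form in $S$, so $y$ is a decomposable circle. This contradicts Lemma~\ref{quadric}(c), because both $C_1$ and $C_2$ are conics.
\end{enumerate}
\end{itemize}
The proof of Theorem~\ref{cmain} is complete. \qed

\subsection{Real forms}

We now prove Theorem~\ref{main}. By Lemma~\ref{analytic}, a smooth hexagonal web of circles has a complexification, and Theorem~\ref{cmain} applies near a generic real point. By analyticity it suffices to identify the web there. We may use the coordinate $z$ of the complex normal form as $\zeta$. The coordinate $w$ is then a M\"obius function of $\bar\zeta$.

{\bf Types I and IV}: There is nothing to prove for type I. In type IV the pencil is real. So it is M\"obius equivalent to a family of concentric circles, concurrent lines or parallel lines. Its group contains the corresponding rotations, dilatations or translations.

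{\bf Type III}: Along a real leaf $t=\const$, the point $\zeta$ is a M\"obius function of $s$ and moves on a circle. So $s$ is real after a M\"obius change, and likewise $t$. The third family is a real pencil, and conjugation permutes its point circles. In the product form these have $z$-coordinates $0$ and $\infty$, so the pencil is $\arg\zeta=\const$ or $|\zeta|=\const$. In the sum form there is a single point circle, with $z=\infty$, so the pencil consists of parallel lines. A rotation makes them horizontal.

{\bf Type II}: The functions $\log(y_j/y_k)$ give a relation of the form \eqref{hex}. Such a relation is unique up to a common factor and additive constants. Hence, up to a common factor, $y_j=c_je^{\kappa\varphi_j}$ with real functions $\varphi_j$ and constants $c_j,\kappa$. Along a leaf, $\zeta$ is a M\"obius function of some $e^{\kappa(\varphi_j-\varphi_k)}$ and moves on a circle. So $\kappa$ is real or purely imaginary.

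If $\kappa$ is imaginary, we have the real type II. If $\kappa$ is real, then $\zeta$ and $\bar\zeta$ are both ratios of linear forms in the three quantities $e^{\kappa\varphi_j}$. The leaves then lift to lines in one plane of $\P^3$. As in Proposition~\ref{split}, all the circles pass through a fixed point, and the web is of type I. \qed

\begin{proof}[Proof of Corollary~\ref{degree}]
In type I the moving factors of the members of $\mathcal K$ form an algebraic curve. Exactly three of them pass through a generic point, so this curve has degree three. In types II--IV each family has an equation that is at most quadratic in a suitable parameter, so it lies on a line or a conic.
\end{proof}

\subsection{Examples and a B\^ocher limit}

\begin{Example}
Let $p_0,\dots,p_3$ be a basis of $V$ in which the null cone has the equation
\[
c_0p_0^2+c_1\big(2p_0p_2-p_1^2\big)+c_2\big(p_2^2-2p_1p_3\big)-c_3p_3^2=0 .
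\]
This form is nondegenerate for generic $c_j$. Put $\gamma(t)=p_0+tp_1+t^2p_2+t^3p_3$. Then
\[
\gamma(t)\gamma(-t)=p_0^2+t^2\big(2p_0p_2-p_1^2\big)+t^4\big(p_2^2-2p_1p_3\big)-t^6p_3^2 .
\]
The four coefficients span only a net of cyclides. So the circles $\gamma(t)$ form a web of type I, and its polar curve is a twisted cubic.
\end{Example}

\begin{Example}
Write $\zeta=X+iY$ and $\rho=X^2+Y^2-1$. The circles $\gamma(c)=\rho-2cX+2c^2$ are doubly tangent to the ellipse $X^2+2Y^2=2$. We have
\[
\gamma(c)\gamma(-c)=\rho^2+4c^2\big(Y^2-1\big)+4c^4 .
\]
This is a conic in the net spanned by $\rho^2$, $Y^2$ and $1$. The net also contains the line of products $(\rho-\lambda Y)(\rho+\lambda Y)$, whose factors are the circles through the foci. Thus Nilov's web \cite{Nilov} for the ellipse of eccentricity $1/\sqrt2$ is of type I.
\end{Example}

\begin{Example}
In type III take $\zeta=a(s)(1+it)$, with the leaves $\arg\zeta=\const$. By the pedal construction, the leaves $s=\const$ are the tangents of a conic with a focus at the origin. This is the web of \cite{Nilov} formed by tangent lines, doubly tangent circles and lines through a focus. Theorem~\ref{main} includes its deformations in which $1+it$ is replaced by an arbitrary circle.
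\end{Example}

The sum form of type III is a limit of the product form, in the same way that B\^ocher's limits relate the systems of \cite{KMS}. Substitute $\zeta=1+\epsilon\zeta'$, $a=1+\epsilon a'$ and $b=1+\epsilon b'$. For $\epsilon\ne0$ this is a conformal change of coordinates, and it becomes singular at $\epsilon=0$. Now
\[
\zeta'=a'(s)+b'(t)+\epsilon a'(s)b'(t),\qquad\epsilon^{-1}\arg\zeta=\operatorname{Im}\zeta'+O(\epsilon).
\]
In the limit the two point circles of the third pencil coalesce, and we obtain the sum form.

\section{Conclusions and discussion}

The hexagonal webs of circles are governed by one alternative, applied to each of the three pairs of families. Either the two intersection points of a pair are conjugate over the field generated by the two families, or the pair lifts to straight lines on a plane or a quadric. The following table summarizes the outcome when the three circles through a point are linearly independent. The dependent case always gives type I.

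\begin{center}
\begin{tabular}{ccc}
\hline
quadric pairs & plane pairs & complex types\\
\hline
0 & at most 1 & I\\
0 & at least 2 & II, IV\\
1 & any number & I, III, IV\\
at least 2 & any number & I, II, III, IV\\
\hline
\end{tabular}
\end{center}

No algebraicity is assumed in the argument. It comes out of Rosenlicht's theorem for split pairs, and out of the theorem of Graf and Sauer for nets.

Two questions remain natural. The first is to describe the moduli within each type, together with all the limits between them, in analogy with the hierarchy of B\^ocher contractions. The second is to classify hexagonal webs of conics. Two conics meet in four points, so the quadratic extensions used here would have to be replaced by extensions of degree up to four.

\end{document}
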